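\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem, mathrsfs}

\newtheorem{introthm}{Theorem}
\newtheorem{introconj}[introthm]{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\U}{\mathscr{U}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Simple Reduced Free Products Are Selfless}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a reduced free product of nontrivial $C^*$-probability spaces is selfless as soon as it is simple, and that simplicity is decided by two inequalities computed from the factors. The states are only assumed to induce faithful GNS representations. In particular, the conjecture of Choda and Dykema holds: a simple reduced free product with a nontracial state is purely infinite. The stable rank one/purely infinite dichotomy also persists without simplicity. Every tracial reduced free product has stable rank one, as Dykema conjectured. Outside one small exceptional family, every nontracial one is purely infinite and simple up to a finite-dimensional quotient and an ideal of compact operators.
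\end{abstract}

\maketitle

\section{Introduction}

Many simple $C^*$-algebras of interest either have stable rank one or are purely infinite. Robert's selfless $C^*$-probability spaces \cite{ROB} form a large class in which this is a theorem. They have stable rank one when the state is tracial, and are purely infinite otherwise. The last case, that of a nonfaithful state, was settled by Gould \cite{GOU} through a study of infinite reduced free products.

For reduced free products themselves, even simplicity has been understood only under extra hypotheses. Avitzour \cite{AVI} obtained it from centered unitaries in the factors. Exact criteria were found for finite-dimensional abelian factors by Dykema \cite{DYK}, and for finite-dimensional tracial factors by Ivanov \cite{IVA}. Families of purely infinite examples appear in \cite{DR,DYK2,CD}. Selflessness has been proved under rapid decay hypotheses \cite{HKR}, under Avitzour's condition \cite{FKOP}, and when one factor is already selfless \cite{ROB,GOU}. More recently, Klisse and Pagliero \cite[Corollary E]{KP} proved it when one factor has a Haar unitary in the centralizer of its state, and Elliott, Li and Niu \cite{ELN} treated further tracial products with enough projections. These results leave open the following conjecture from \cite{CD}, which we state as in \cite{GOU}.

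\begin{introconj}[Choda--Dykema]\label{conj}
A simple reduced free product of two nontrivial $C^*$-probability spaces with faithful GNS representations is purely infinite if one of the two states is nontracial.
\end{introconj}

Throughout, $J$ is a set with at least two elements. For $j\in J$, $(A_j,\varphi_j)$ is a $C^*$-probability space with $A_j\neq\CC$ whose GNS representation, on $H_j$, is faithful. We write $(C,\omega):=\ast_{j\in J}(A_j,\varphi_j)$, acting on its GNS space $H$, and $\K:=\K(H)$.

Our criterion uses two numbers from each factor. The part of $\varphi_j$ carried by an irreducible representation $\sigma$ of $A_j$ has a density $D_\sigma$. The \emph{mass} of $\sigma$ is $m(\sigma):=(\sum_k d_k^{-1})^{-1}$, where the $d_k$ are the nonzero eigenvalues of $D_\sigma$. Let $\alpha_j$ be the largest mass of a $\sigma$ with $D_\sigma$ invertible, and $\beta_j$ the largest mass of a $\sigma$ that does not vanish on $A_j\cap\K(H_j)$; see definition \ref{mass}. For commutative $A_j$, these are the weights of the largest atom and of the largest isolated atom.

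\begin{introthm}[Theorem \ref{main2}]\label{main}
The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $C$ is simple.
\item $(C,\omega)$ is selfless.
\item $(C,\omega)$ is completely selfless.
\item $\sum_{j}(1-\alpha_j)>1$ and, if $J$ is finite, $\sum_{j}(1-\beta_j)\geq1$.
\end{enumerate}
In this case, $C$ is purely infinite if some $\varphi_j$ is nontracial. Otherwise $C$ has stable rank one, strict comparison, and a unique tracial state.
\end{introthm}

In particular, conjecture \ref{conj} is true. For faithful states we have $\beta_j\leq\alpha_j$, so (iv) is the single inequality $\sum_j(1-\alpha_j)>1$.

We can also say how simplicity fails. Call the family \emph{exceptional} if $|J|=2$ and both $H_j$ are two-dimensional. This means that each of the two factors is either $\CC^2$, or $M_2$ with a pure state.

\begin{introthm}[Theorem \ref{structure2}]\label{structure}
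If the family is not exceptional, then $C$ has a smallest ideal $I$ not contained in $\K$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item $C/I$ is finite-dimensional, and it is zero if and only if $\sum_j(1-\alpha_j)>1$.
\item $C\cap\K=0$ if and only if $J$ is infinite or $\sum_j(1-\beta_j)\geq1$.
\item $I/(I\cap\K)$ is simple, and it is purely infinite if some $\varphi_j$ is nontracial.
\end{enumerate}
\end{introthm}

Gould \cite[Theorem 6]{GOU} finds an essential purely infinite simple ideal when $J$ is infinite and every $\varphi_j$ is nonfaithful, and gives a sufficient condition for it to be all of $C$. Theorem \ref{structure} allows finite $J$, needs only one nontracial state, and gives the exact condition. We compare the two in corollary \ref{infinite}.

The finite side of the dichotomy needs no simplicity at all. Dykema \cite{DYK} conjectured the following, and proved it for finite-dimensional abelian factors. Under Avitzour's condition it is due to Dykema, Haagerup and R{\o}rdam \cite{DHR}.

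\begin{introthm}[Theorem \ref{sr2}]\label{sr}
If every $\varphi_j$ is tracial, then $C$ has stable rank one.
\end{introthm}

The proofs compare $C$ with the projections of $H$ onto words with a given first letter. Our route to pure infiniteness follows \cite[Lemma 2.3]{GOU}, where all multiples of one positive element are placed below every other one. There the element comes from the kernel of a state, and infinitely many factors provide room. Here it is the norm limit of $w^{*n}w^n$ for a word $w$ of length two, and aperiodic words provide the room. Kumar, Lu and Wang \cite{KLW} use a limit of this form for a Wick operator in a $q$-Araki--Woods algebra, and like us they then pass from a rank one completely positive map to the state. In the tracial case we verify Ozawa's isometry criterion \cite{OZA}. The masses are those governing the atomic part of a free product of von Neumann algebras \cite{DYK3,UED}. The operator inequalities in proposition \ref{quotients} are analogous to those of Kuhn and Steger \cite{KS} for representations of free groups.

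\section{Main Results}

We begin with definitions and the outside results that we use. Ideals are closed and two-sided, and inner products are linear in the second variable. For a $C^*$-probability space $(A,\varphi)$, that is, a unital $C^*$-algebra with a state, $\hat x\in H_\varphi$ is the GNS vector of $x$, and $H_\varphi^\circ:=H_\varphi\ominus\CC\hat1$. Elements of $\ker\varphi$ are called \emph{centered}.

\begin{defn}
Let $A\neq\CC$ and let $\varphi$ induce a faithful GNS representation. Then $(A,\varphi)$ is \emph{selfless} \cite{ROB} if, for some ultrafilter $\U$, the diagonal embedding of the first factor extends to a state-preserving embedding $(A,\varphi)*(A,\varphi)\to(A,\varphi)^\U$. It is \emph{completely selfless} \cite{OZA} if this embedding can be chosen to induce an embedding $(A*A)\otimes_{\min} D\to(A\otimes_{\min} D)^\U$ for every $C^*$-algebra $D$.
\end{defn}

\begin{enumerate}[label=(R\arabic*)]
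\item A selfless $(A,\varphi)$ is simple. If $\varphi$ is tracial, it is the unique tracial state, and $A$ has stable rank one and strict comparison (\cite[Theorem 3.1]{ROB}, \cite[Theorem 2]{GOU}).
\item A unital, purely infinite, simple $C^*$-algebra is completely selfless for every state \cite[Theorem 3]{OZA}.
\item Let $\varphi$ induce a faithful GNS representation. Suppose that an isometry $T\in\B(H_\varphi)^\U$ satisfies $T+T^*\in A^\U$, $T^*xT=\varphi(x)1$ and $T^*\hat x=0$ for all $x\in A$. Then $(A,\varphi)$ is completely selfless (\cite[Theorem 13]{OZA}; in this form, apply \cite[Theorem C]{KP} to $T\otimes1$).
\item A separable simple $C^*$-algebra with a faithful tracial state, whose Cuntz semigroup is almost unperforated and almost divisible, has stable rank one \cite{LIN}.
\end{enumerate}

We write $\precsim$ for Cuntz subequivalence and $[x]$ for the Cuntz class of $x$. Recall that if $x,y\geq0$ and $x\leq y+\epsilon1$, then $(x-\epsilon)_+\precsim y$.

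\begin{defn}\label{mass}
Let $\sigma$ be an irreducible representation of $A$ on $K_\sigma$, with central cover $z_\sigma\in A^{**}$. Thus $z_\sigma A^{**}\cong\B(K_\sigma)$, and $\varphi(z_\sigma x)=\Tr(D_\sigma\sigma(x))$ for a unique positive trace class operator $D_\sigma$. If $D_\sigma$ has finite rank $n\geq1$ and nonzero eigenvalues $d_1,\dots,d_n$, put $m(\sigma):=(\sum_kd_k^{-1})^{-1}$. Otherwise put $m(\sigma):=0$. With $\sup\emptyset=0$, define
\begin{align*}
\alpha(A,\varphi)&:=\sup\{m(\sigma): D_\sigma\text{ is invertible}\},\\
\beta(A,\varphi)&:=\sup\{m(\sigma):\sigma(A\cap\K(H_\varphi))\neq0\},
\end{align*}
where for $\beta$ we assume $A\subseteq\B(H_\varphi)$. Let $\alpha_j,\beta_j$ be these numbers for $(A_j,\varphi_j)$.
\end{defn}

We identify equivalent representations. Then $\sum_\sigma\Tr D_\sigma\leq1$, and $m(\sigma)\leq n^{-2}\Tr D_\sigma$ by Cauchy--Schwarz. So the suprema are attained when positive, and $m(\sigma)\leq\frac14$ when $n\geq2$. If $D_\sigma$ is invertible, then $\sigma$ is finite-dimensional. Also $\alpha_j<1$, as $\varphi_j$ is not a character.

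The ideal $A\cap\K(H_\varphi)$ is the direct sum of the algebras $\K(K_\sigma)$, over those $\sigma$ that do not vanish on it. For such $\sigma$, we have $z_\sigma H_\varphi=K_\sigma\otimes\CC^n$ with $n$ finite. The vector $z_\sigma\hat1$ is cyclic there, so $D_\sigma$ has rank $n$, and $z_\sigma\hat 1$ has Schmidt coefficients $\sqrt{d_k}$. Hence the vector state of $\hat 1$ is faithful on the summand $z_\sigma A'\cong M_n$ of the commutant, with the same eigenvalues $d_k$. If $\varphi$ is faithful, these $D_\sigma$ are invertible, so $\beta\leq\alpha$.

Next we fix notation on
\[H=\CC\xi\oplus\bigoplus_{n\geq1}\ \bigoplus_{j_1\neq\cdots\neq j_n}H^\circ_{j_1}\otimes\cdots\otimes H^\circ_{j_n}.\]
We view $H_j=\CC\xi\oplus H_j^\circ$ as a subspace. Let $P_j$ be the projection onto the tensors beginning in $H_j^\circ$, and $E_j:=1-P_j$. Under $H\cong H_j\otimes E_jH$, the algebra $A_j$ acts on the first leg, and $E_j$ projects onto $\hat1\otimes E_jH$. So for $x,x_i\in A_j$ with the $\hat x_i$ orthonormal,
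\begin{equation}\label{bessel}
E_jxE_j=\varphi_j(x)E_j,\qquad \sum_ix_iE_jx_i^*\leq1.
\end{equation}

Let $1-F_j$ be the projection onto the tensors ending in $H_j^\circ$. Under $H\cong F_jH\otimes H_j$, the last leg carries a normal representation $R_j$ of $\B(H_j)$. It commutes with $A_k$ for $k\neq j$. For $x\in A_j$, the commutator $[x,R_j(y)]$ is $[x,y]$ on $H_j$ and zero on $H_j^\perp$ (cf.\ \cite[Section 1.6]{VDN}). Hence $R_j(A_j')\subseteq C'$. Moreover, for a unit vector $\theta\in H_j^\circ$, the partial isometry $V_\theta\eta:=F_j\eta\otimes\theta$ is the image under $R_j$ of a rank one operator. So it commutes with $C$ modulo $\K$.

A \emph{reduced word} is a product $w=x_1\cdots x_n$ of centered $x_i\in A_{j_i}$ with $j_1\neq\cdots\neq j_n$. It satisfies $w\zeta=\hat w\otimes\zeta$ for $\zeta\in E_{j_n}H$. Let $C_r$ be the span of $1$ and the reduced words of length at most $r$, and $C_\infty:=\bigcup_rC_r$. A letter acts only at the first position of a tensor, and changes its length by at most one. So let $c\in C_r$, and let $\eta$ be a simple tensor of length $n>r$ ending in $H_j^\circ$. Then $c\eta$ is a sum of tensors ending in $H_j^\circ$, of lengths between $n-r$ and $n+r$, and
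\begin{equation}\label{local}
c(\eta\otimes\zeta)=(c\eta)\otimes\zeta\qquad(\zeta\in E_jH).
\end{equation}

\subsection*{The two obstructions}
The first lemma explains the formula for the mass. It does not require a faithful GNS representation.

\begin{lem}\label{bounded}
Let $\pi$ be a unital representation of $A$ with $\|\pi(x)\|\leq M\|\hat x\|$ for all $x$. Let $\tilde\pi:H_\varphi\to\pi(A)$ be the bounded map with $\tilde\pi(\hat x)=\pi(x)$. Then $\pi(A)$ is finite-dimensional, and $D_\sigma$ is invertible for each irreducible constituent $\sigma$ of $\pi$. For every orthonormal basis $(\eta_i)$ of $H_\varphi^\circ$,
\[\sum_i\tilde\pi(\eta_i)\tilde\pi(\eta_i)^*=\sum_\sigma\Big(\frac1{m(\sigma)}-1\Big)\pi(z_\sigma).\]
Conversely, an irreducible $\sigma$ with $D_\sigma$ invertible satisfies such a bound.
\end{lem}

\begin{proof}
The $C^*$-algebra $\pi(A)$ is a quotient of a Hilbert space, hence reflexive, hence finite-dimensional. Let $z:=\sum_\sigma z_\sigma$, so that $zA^{**}\cong\pi(A)$. By Kaplansky density, $\tilde\pi(\hat x)=\pi(x)$ for all $x\in A^{**}$. Thus $\varphi$ is faithful on $zA^{**}$, and $\tilde\pi$ vanishes on $(1-z)H_\varphi$.

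Take matrix units $e_{kl}$ of $z_\sigma A^{**}$ diagonalizing $D_\sigma$. The vectors $d_l^{-1/2}\hat e_{kl}$ are an orthonormal basis of $z_\sigma H_\varphi$, and $\sum_{k,l}d_l^{-1}e_{kl}e_{kl}^*=z_\sigma/m(\sigma)$. The sum of $\tilde\pi(\eta)\tilde\pi(\eta)^*$ over an orthonormal basis of $H_\varphi$ does not depend on the basis, and $\tilde\pi(\hat1)=1$. This gives the formula. The converse follows from $\varphi(x^*x)\geq\Tr(D_\sigma\sigma(x^*x))$.
\end{proof}

The next proof ends with the power trick of Cowling, Haagerup and Howe \cite{CHH}.

\begin{lem}\label{exist}
For each $j$, let $B_j\subseteq A_j$ be a unital $C^*$-subalgebra, and $\sigma_j$ an irreducible representation of $B_j$ with invertible density relative to $\varphi_j|_{B_j}$. Suppose $\sum_j(1-m(\sigma_j))\leq1$. Then at most one $\sigma_j$ is not a character, and there is a representation of $C^*(\bigcup_jB_j)\subseteq C$ on $\bigotimes_jK_{\sigma_j}$ restricting to $\sigma_j$ on each $B_j$.
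\end{lem}

\begin{proof}
Put $m_j:=m(\sigma_j)$ and $t_j:=m_j^{-1}-1$. At most one $m_j$ is at most $\frac14$. This gives the first claim, and shows that $m_*:=\inf_jm_j>0$. Let $\pi$ be the resulting representation of the algebraic free product of the $B_j$.

Let $s_n(j)$ be the sum of $t_{j_1}\cdots t_{j_n}$ over $j=j_1\neq\cdots\neq j_n$. Then $s_n(j)\leq(1-m_j)/m_*$. This is clear for $n=1$, and follows inductively from $t_j\sum_{k\neq j}(1-m_k)\leq t_jm_j=1-m_j$.

Choose an orthonormal basis of each $\overline{B_j\xi}\ominus\CC\xi$. For a tensor $\eta=\eta_1\otimes\cdots\otimes\eta_n$ of basis vectors, put $\tilde\pi(\eta):=\tilde\sigma_{j_1}(\eta_1)\cdots\tilde\sigma_{j_n}(\eta_n)$, and put $\tilde\pi(\xi):=1$. If $x$ is a combination of $1$ and reduced words of length at most $r$, then $\pi(x)=\sum_\eta\langle\eta,x\xi\rangle\tilde\pi(\eta)$, summed over $\eta$ of length at most $r$. By Cauchy--Schwarz and lemma \ref{bounded},
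\[\|\pi(x)\|^2\leq\|x\xi\|^2\Big(1+\sum_{n=1}^r\sum_js_n(j)\Big)\leq\frac{r+1}{m_*}\|x\|_C^2.\]
Apply this to $(x^*x)^n$, which has length at most $2nr$, and take $4n$-th roots. Letting $n\to\infty$ gives $\|\pi(x)\|\leq\|x\|_C$.
\end{proof}

\begin{defn}
Let $\Sigma$ be the set of families $\sigma=(\sigma_j)_{j\in J}$, where $\sigma_j$ is an irreducible representation of $A_j$ with $D_{\sigma_j}$ invertible and $\sum_j(1-m(\sigma_j))\leq1$. For $\sigma\in\Sigma$, let $\pi_\sigma$ be the finite-dimensional irreducible representation of $C$ given by lemma \ref{exist}.
\end{defn}

Note that $\Sigma\neq\emptyset$ if and only if $\sum_j(1-\alpha_j)\leq1$. Indeed, as all $\alpha_k<1$, this inequality forces every $\alpha_j$ to be positive, hence attained.

\begin{prop}\label{compacts}
$C\cap\K\neq0$ if and only if $J$ is finite and $\sum_j(1-\beta_j)<1$.
\end{prop}

\begin{proof}
Suppose $J$ is finite and $\sum_j(1-\beta_j)<1$. Each $\beta_j$ is positive, so it is attained at some $\sigma_j$ with $\K(K_{\sigma_j})\subseteq A_j$. There is $i\in J$ such that $D_{\sigma_j}$ has rank one for all $j\neq i$. For $j\neq i$, let $e_j\in A_j$ be the support of $D_{\sigma_j}$. Let $e_{kl}\in A_i$, for $1\leq k,l\leq n$, be matrix units diagonalizing $D_{\sigma_i}$ on its support. The vectors $d_k^{-1/2}\hat e_{1k}$ form an orthonormal basis of $e_{11}H_i$, and $\beta_j^{-1/2}\hat e_j$ is a unit vector spanning $e_jH_j$. Therefore
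\begin{equation}\label{angles}
\sum_kd_k^{-1}e_{1k}E_ie_{k1}=e_{11},\qquad e_jE_je_j=\beta_je_j\quad(j\neq i).
\end{equation}
Consider the positive element
\[y:=1-e_{11}+\sum_{j\neq i}\sum_ke_{1k}(1-e_j)e_{k1}.\]
Apply lemma \ref{exist} to $B_i=C^*(1,e_{kl})$ and $B_j=C^*(1,e_j)$. It gives a representation on $\CC^n$ sending the $e_{kl}$ to the standard matrix units and each $e_j$ to $1$. The image of $y$ is not invertible, so neither is $y$.

Suppose $y\zeta_p\to0$ for a weakly null sequence of unit vectors $\zeta_p$. Then $(1-e_{11})\zeta_p\to0$. The vectors $\zeta_{p,k}:=e_{k1}\zeta_p$ are weakly null in $p$, have norm tending to $1$, and satisfy $(1-e_j)\zeta_{p,k}\to0$. The weights $\beta_i/d_k$ sum to $1$, and $1-\sum_jP_j$ has rank one. So \eqref{angles} gives
\[1=\lim_p\sum_k\frac{\beta_i}{d_k}\sum_j\|P_j\zeta_{p,k}\|^2=\sum_j(1-\beta_j),\]
a contradiction. Thus $0$ is an isolated eigenvalue of $y$ of finite multiplicity, and its spectral projection lies in $C\cap\K$.

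Conversely, suppose $C$ contains a nonzero finite rank projection $e$. If $J$ is infinite, choose unit vectors $\theta_p\in H_{j_p}^\circ$ with the $j_p$ distinct. Then $\|[V_{\theta_p},e]\|\to0$, $V_{\theta_p}^*V_{\theta_p}\to1$ strongly, and $V_{\theta_p}\to0$ weakly. For $\zeta\in eH$ we get $\|\zeta\|=\lim_p\|eV_{\theta_p}\zeta\|=0$, which is absurd. So $J$ is finite.

Let $z_j\in A_j'$ be the support projection of $A_j\cap\K(H_j)$. For $x\in C$, the compression of $x^*ex$ to $H_j$ is compact and lies in $A_j$, so $1-z_j$ annihilates it. Hence
\[R_j(1-z_j)ex\xi=ex(1-z_j)\xi=0,\]
and $R_j(z_j)e=e$ because $\xi$ is cyclic. So the normal representation $R_j$ of $A_j'$ on the finite-dimensional space $eH$ factors through finitely many of the summands $z_\sigma A_j'$ described after definition \ref{mass}. Their masses are at most $\beta_j$, and in particular $\beta_j>0$. Let $\mathcal F_j$ be the sum of these summands. Choose centered $x_{j,l}\in\CC1+\mathcal F_j$ such that the $x_{j,l}\xi$ are an orthonormal basis of $(\CC1+\mathcal F_j)\xi\ominus\CC\xi$. By lemma \ref{bounded},
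\[\sum_lR_j(x_{j,l})R_j(x_{j,l})^*\geq t_j:=\beta_j^{-1}-1\quad\text{on }eH.\]

Let $w\in C'$ range over $1$ and the products $R_{j_1}(x_{j_1,l_1})\cdots R_{j_n}(x_{j_n,l_n})$ with $j_1\neq\cdots\neq j_n$. The vectors $w\xi$ are orthonormal. For a unit vector $\zeta\in eH$ and $x\in C$,
\[\sum_w|\langle w^*\zeta,ex\xi\rangle|^2=\sum_w|\langle x^*\zeta,w\xi\rangle|^2\leq\|x^*\zeta\|^2.\]
Finitely many vectors $ex\xi$ span $eH$, so
\[Z:=1+\sum_{n\geq1}\sum_{j_1\neq\cdots\neq j_n}t_{j_1}\cdots t_{j_n}\leq\sum_w\|w^*\zeta\|^2<\infty.\]
The part $Z_j$ of this sum with $j_1=j$ satisfies $Z_j=t_j(Z-Z_j)$, that is, $Z_j=(1-\beta_j)Z$. As $Z=1+\sum_jZ_j$, we conclude that $\sum_j(1-\beta_j)=1-1/Z<1$.
\end{proof}

\subsection*{Ideals and pure infiniteness}
From here through proposition \ref{toeplitz}, the family is not exceptional. We can then fix an index $1\in J$, a centered $a\in A_1$, and centered $b_0,b_1$, each in a factor other than $A_1$, such that $\hat a,\hat b_0,\hat b_1$ are orthonormal. If all the states are tracial, we choose them self-adjoint. Put
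\[P:=P_1,\qquad E:=E_1,\qquad g_i:=ab_i,\qquad g_s:=g_{s_1}\cdots g_{s_n}\quad(s\in\{0,1\}^n).\]
For $\zeta\in PH$ we have $g_s\zeta=\hat g_s\otimes\zeta$. So for $s$ of a fixed length, the $g_s$ are isometries of $PH$ into itself with orthogonal ranges. By \eqref{local}, if $c\in C_r$ and $x$ is a combination of reduced words of length greater than $r$ that do not end in $A_1$, then
\begin{equation}\label{append}
\omega(g_0^{*n}x^*cxg_0^n)=\omega(x^*cx)\qquad(n\geq0).
\end{equation}

\begin{lem}\label{marker}
Let $r\geq1$ and $c\in C_r$. For $s\in\{0,1\}^n$, put $v_s:=g_0^{2r}g_1g_s$. Then
\[Pv_s^*cv_tP=\delta_{s,t}\,\omega(g_0^{*r}cg_0^r)P\qquad(s,t\in\{0,1\}^n).\]
\end{lem}

\begin{proof}
Let $\gamma:=g_0^r\xi$, a tensor of length $2r$. Write $c\gamma=\sum_{k=r}^{3r}\eta_k$ with $\eta_k$ of length $k$. For $\zeta,\zeta'\in PH$, \eqref{local} gives
\[cv_t\zeta=\sum_k\eta_k\otimes\gamma\otimes\hat a\otimes\hat b_1\otimes\hat g_t\otimes\zeta,\qquad v_s\zeta'=\gamma\otimes\gamma\otimes\hat a\otimes\hat b_1\otimes\hat g_s\otimes\zeta'.\]
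In each tensor, the displayed $\hat b_1$ is preceded by $2r+1$ letters from $\{\hat a,\hat b_0\}$. Compare the $k$-th summand with $v_s\zeta'$. If $k\neq2r$, the two displayed letters $\hat b_1$ are between $1$ and $r$ places apart. The earlier one then faces $\hat a$ or $\hat b_0$, so the vectors are orthogonal. The summand $k=2r$ contributes $\langle\gamma,c\gamma\rangle\delta_{s,t}\langle\zeta',\zeta\rangle$.
\end{proof}

The following lemma replaces the infinite tail of factors used in \cite{GOU}.

\begin{lem}\label{key}
Let $c\in C_+\setminus\K$ and $n\geq1$. There are $x_1,\dots,x_n\in C$ such that $[Px_i^*cx_kP]_{i,k}\geq P\otimes1_n$.
\end{lem}

\begin{proof}
Let $j_0$ be the index of the factor containing $b_0$. As $F_1+F_{j_0}$ is invertible, $F_jc$ is noncompact for some $j\in\{1,j_0\}$. Let $4\delta$ be its essential norm. Choose $r\geq1$ and a self-adjoint $c'\in C_r$ with $\|c-c'\|<\delta$.

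Let $V$ be an alternating product of more than $r$ of the operators $V_{\hat a},V_{\hat b_0}$, such that $V^*V=F_j$ and the last letter appended is $\hat b_0$. Since $V^*cV-F_jc$ is compact, $\|V^*cV\|\geq4\delta$. The range of $V$ lies in the closed span of the tensors of length greater than $r$ that do not end in $H_1^\circ$. So there is a combination $x$ of reduced words of length greater than $r$, not ending in $A_1$, with $\omega(x^*x)=1$ and $\omega(x^*cx)>3\delta$.

Choose $q$ with $x^*x,x^*c'x\in C_q$, and distinct strings $s_1,\dots,s_n$ of equal length. Put $x_i:=xg_0^{2q}g_1g_{s_i}$. Lemma \ref{marker} and \eqref{append} give
\[Px_i^*x_kP=\delta_{i,k}P,\qquad Px_i^*c'x_kP=\delta_{i,k}\,\omega(x^*c'x)P.\]
As $\omega(x^*c'x)>2\delta$ and $c\geq c'-\delta$, we get $[Px_i^*cx_kP]\geq\delta P\otimes1_n$. Now rescale the $x_i$.
\end{proof}

\begin{prop}\label{quotients}
Let $\pi$ be an irreducible representation of $C$ with $\ker\pi\not\subseteq\K$. Then $\pi\cong\pi_\sigma$ for some $\sigma\in\Sigma$.
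\end{prop}

\begin{proof}
By Arveson's theorem, $\pi$ extends to a unital completely positive map $\Theta:\B(H)\to\B(H_\pi)$, which is then a $C$-bimodule map. Put $p_j:=\Theta(P_j)$, and let $\mu_j$ be the minimum of its spectrum. All finite sums of distinct $p_j$ are at most $1$.

First we show that $\mu_j>0$. Lemma \ref{key} gives $y\in(\ker\pi)_+$ with $PyP\geq P$. Let $w$ be a reduced word beginning in $A_1$ and ending in $A_j$, with $\|\hat w\|=1$. Then $E_jw^*ywE_j\geq E_j$. If $\mu_j=0$, some state $\rho$ has $\rho\Theta(E_j)=1$. Then $0=\rho\Theta(w^*yw)=\rho\Theta(E_jw^*ywE_j)\geq1$, which is absurd.

Let $S:=\sum_j\mu_j\in(0,1]$. Then $1-p_j\geq S-\mu_j>0$. Applying $\Theta$ to $xE_jx^*\leq\|\hat x\|^2$ gives $(S-\mu_j)\|\pi(x)\|^2\leq\|\hat x\|^2$ for $x\in A_j$. So lemma \ref{bounded} applies to $\pi_j:=\pi|_{A_j}$. By \eqref{bessel} and continuity, every finite orthonormal family $(\eta_i)$ in $H_j$ satisfies
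\begin{equation}\label{transfer}
\sum_i\tilde\pi_j(\eta_i)(1-p_j)\tilde\pi_j(\eta_i)^*\leq1.
\end{equation}
Let $m_j$ be the largest mass of a constituent of $\pi_j$. Use \eqref{transfer} for $\xi$ together with finite subsets of a basis of $H_j^\circ$. Lemma \ref{bounded} yields $p_j\geq(S-\mu_j)(m_j^{-1}-1)$, and so $\mu_j\geq S(1-m_j)$. Summing over $j$,
\begin{equation}\label{sum}
\sum_j(1-m_j)\leq1.
\end{equation}

We claim that the algebras $\pi(A_j)$ commute with each other. If not, there are noncommuting projections $f\in\pi(A_j)$ and $f_1\in\pi(A_k)$ with $j\neq k$. Then $C^*(1,f,f_1)$ has a two-dimensional irreducible representation. Extend it to a unital completely positive map $\B(H_\pi)\to M_2$, and compose with the normalized trace. This gives a state $\rho$ with $f,f_1$ in its centralizer and $\rho(f)=\rho(f_1)=\frac12$.

Identify $\pi(A_j)$ with a summand $zA_j^{**}$, on which $\varphi_j$ is faithful. Let $f':=z-f$, $t:=\varphi_j(f)$, $t':=\varphi_j(f')$ and $q:=1-p_j$. By \eqref{transfer},
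\[Y:=t^{-1}fqf+t'^{-1}f'qf'\leq1.\]
Hence $\rho(fqf)\leq t/2$ and $\rho(f'qf')\leq t'/2$. So $\rho(q)\leq(t+t')/2\leq\frac12$, that is, $\rho(p_j)\geq\frac12$. In the same way $\rho(p_k)\geq\frac12$. Since every $p_l$ is invertible, $J=\{j,k\}$ and all these inequalities are equalities. Thus $\varphi_j(z)=1$ and $\rho(Y)=1$.

It follows that $\tilde\pi_j:H_j\to\pi(A_j)$ is bijective. Let $N$ be the image of $\{\hat f,\hat f'\}^\perp$. By \eqref{transfer} and $\rho(Y)=1$, each $x\in N$ has $\rho(xqx^*)=0$. As $q$ is invertible, $N$ lies in the right ideal $\{x\in\pi(A_j):\rho(xx^*)=0\}$. This right ideal meets $\CC f+\CC f'$ trivially, and $N$ has codimension two, so the two coincide. Now $\varphi_j$ vanishes on $N$, because $\xi=\hat f+\hat f'$. For $x\in N$ we have $xx^*\in N$, so $\varphi_j(xx^*)=0$ and $x=0$. Hence $\dim H_j=2$, and likewise $\dim H_k=2$. The family is then exceptional, a contradiction.

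By the claim and irreducibility, each $\pi(A_j)$ has trivial center. So $\pi_j$ is a multiple of one irreducible representation $\sigma_j$. By \eqref{sum}, $\sigma=(\sigma_j)$ lies in $\Sigma$, and $\pi\cong\pi_\sigma$.
\end{proof}

The next lemma is used on both sides of the dichotomy.

\begin{lem}\label{limit}
Let $\Psi(x):=\sum_{i=1}^dw_ixw_i^*$ with $w_i\in C$. Let $Q\in\B(H)$ be a nonzero projection and $0\leq\lambda<1$. Suppose $Q\Psi^n(1)Q=Q$ and $\|\Psi^n(1-Q)\|\leq\lambda^{2n}$ for all $n\geq1$. Then $\Psi^n(1)$ converges in norm to some $h\in C_+$ with $QhQ=Q$.
\end{lem}

\begin{proof}
Write $\Psi^n(x)=W(x\otimes1)W^*$ for a row $W$. Then $M_n:=\|W\|^2=\|\Psi^n(1)\|\geq1$ and $\|W((1-Q)\otimes1)\|\leq\lambda^n$. The element $y:=\Psi(1)-1$ has $QyQ=0$, so $y=(1-Q)y+Qy(1-Q)$. Hence
\[\|\Psi^{n+1}(1)-\Psi^n(1)\|=\|\Psi^n(y)\|\leq2\|y\|\lambda^nM_n^{1/2}.\]
This gives $M_{n+1}\leq(1+2\|y\|\lambda^n)M_n$, so $(M_n)$ is bounded. The same estimate then shows that $(\Psi^n(1))$ is Cauchy.
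\end{proof}

\begin{prop}\label{nontracial}
If some $\varphi_j$ is nontracial, there is $h\in C_+\setminus\K$ such that $n[h]\leq[c]$ for all $c\in C_+\setminus\K$ and all $n\geq1$.
\end{prop}

\begin{proof}
Choose $k\neq1$ so that $\varphi_1$ or $\varphi_k$ is nontracial. A nontracial one of these two factors contains $u$ with $\omega(uu^*)<\omega(u^*u)$. Centering $u$ lowers both sides equally, so we may take $u$ centered with
\[\lambda^2:=\omega(uu^*)<\omega(u^*u)=1.\]
In the other factor take a centered self-adjoint $u'$ with $\omega(u'^2)=1$. Let $w$ be the product of $u$ and $u'$, with the letter from $A_1$ first.

Then $w^m$ is isometric on $PH$. Also $w^{*m}\zeta=(w^{*m}\xi)\otimes\zeta$ for $\zeta\in EH$, so $\|Ew^m\|=\lambda^m$. Apply lemma \ref{limit} with $\Psi(x)=w^*xw$ and $Q=P$. It gives $h:=\lim_mw^{*m}w^m$ with $PhP=P$. As $P$ has infinite rank, $h\notin\K$.

Given $c$ and $n$, take $x_i$ from lemma \ref{key} and put $Y:=[x_i^*cx_k]\in M_n(C)_+$, so that $Y\precsim c$. Write $W_m:=w^m\otimes1_n$ and $\bar P:=P\otimes1_n$. The $W_m$ are bounded and $W_m-\bar PW_m\to0$. Moreover,
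\[W_m^*\bar PY\bar PW_m\geq W_m^*\bar PW_m\longrightarrow h\otimes1_n.\]
So for each $\epsilon>0$ and large $m$, we have $h\otimes1_n\leq W_m^*YW_m+\epsilon1$. Thus $(h\otimes1_n-\epsilon)_+\precsim c$ for every $\epsilon>0$.
\end{proof}

\begin{thm}\label{structure2}
Suppose the family is not exceptional. Then $\Sigma$ is finite, and $I:=\bigcap_{\sigma\in\Sigma}\ker\pi_\sigma$ is the smallest ideal of $C$ not contained in $\K$, where $I=C$ if $\Sigma=\emptyset$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $C/I\cong\bigoplus_{\sigma\in\Sigma}\pi_\sigma(C)$, and $I=C$ if and only if $\sum_j(1-\alpha_j)>1$.
\item $C\cap\K=0$ if and only if $J$ is infinite or $\sum_j(1-\beta_j)\geq1$.
\item $I/(I\cap\K)$ is simple, and it is purely infinite if some $\varphi_j$ is nontracial.
\end{enumerate}
\end{thm}

\begin{proof}
Fix two indices, and let $\epsilon>0$ be the smaller of the corresponding numbers $1-\alpha_k$. Every $\sigma'\in\Sigma$ satisfies $m(\sigma'_j)\geq\sum_{k\neq j}(1-\alpha_k)\geq\epsilon$. This leaves finitely many choices for $\sigma_j'$ at each $j$. Fix $\sigma\in\Sigma$. If $\sigma_j'\neq\sigma_j$, then $1-m(\sigma_j)\geq m(\sigma'_j)\geq\epsilon$, which holds for only finitely many $j$. So $\Sigma$ is finite, and (i) follows. Part (ii) is proposition \ref{compacts}.

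The powers of $g_0$ are linearly independent modulo $\K$. Indeed, the sequence $g_1^k\xi$ is weakly null, while $\|\sum_nc_ng_0^ng_1^k\xi\|^2=\sum_n|c_n|^2$. As $I$ has finite codimension, $I\not\subseteq\K$. Any ideal not contained in $\K$ is the intersection of the primitive ideals containing it, so it contains $I$ by proposition \ref{quotients}. In particular, $\bar I:=I/(I\cap\K)$ is simple.

Suppose some $\varphi_j$ is nontracial. The element $h$ of proposition \ref{nontracial} lies in $I$ and has nonzero image $\bar h\in\bar I$. Let $x,y\in\bar I_+$ be nonzero and $\delta>0$. By simplicity, $[(x-\delta)_+]\leq n[\bar h]$ for some $n$. Lifting $y$ to $I_+$ shows that $n[\bar h]\leq[y]$. Hence $x\precsim y$. Since also $2[\bar h]\leq[\bar h]$, we have $\bar I\neq\CC$, and $\bar I$ is purely infinite.
\end{proof}

\subsection*{The tracial case}
When all $\varphi_j$ are tracial, $\omega$ is a faithful trace. We write $\tau$ for it, and also for its unnormalized extension to $M_N(C)$.

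\begin{prop}\label{toeplitz}
Suppose all $\varphi_j$ are tracial and the family is not exceptional. Let $e\in M_N(I)_+$, let $\mathcal F\subseteq M_N(C)$ be finite, and let $\epsilon>0$ and $\ell\geq1$. There is $T\in M_N(\B(H))$ such that
\[T+T^*\in M_N(C),\qquad\|T^*cT-\tau(ec)e\|<\epsilon\quad(c\in\mathcal F),\]
and the entries of $T$ have ranges orthogonal to all tensors of length at most $\ell$.
\end{prop}

\begin{proof}
As $a,b_0,b_1$ are self-adjoint, each $g_s^*$ maps $EH$ isometrically into itself. Let $\Psi(x):=\frac12(g_0xg_0^*+g_1xg_1^*)$. Then $E\Psi^n(1)E=E$, and $\Psi^n(P)$ is $2^{-n}$ times a projection. By lemma \ref{limit}, $\Psi^n(1)$ converges to some $h$ with $EhE=E$. So $h\notin\K$, and the ideal generated by $h$ contains $I$.

With respect to $H=PH\oplus EH$, each $g_i$ is upper triangular with contractions on the diagonal. Therefore
\begin{equation}\label{growth}
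\|g_s\|\leq1+n\max(\|g_0\|,\|g_1\|)\qquad(s\in\{0,1\}^n).
\end{equation}

Adding $1$ to $\mathcal F$ bounds $\|T\|$, so we are free to perturb $e$ and the other members of $\mathcal F$. We may therefore assume that $\mathcal F\subseteq M_N(C_\infty)$ and $e=\sum_{k=1}^my_khy_k^*$, with columns $y_k\in M_{N,1}(C_\infty)$. Choose $q$ so that $C_q$ contains the entries of the $y_k$ and all $y_k^*cy_l$ with $c\in\mathcal F$. Take $n$ with $2n>q+\ell$ and $2^n\geq m^2$, and put
\[\Lambda:=\{1,\dots,m\}\times\{0,1\}^n,\qquad u_{(k,s)}:=2^{-n/2}y_kg_s,\qquad r:=q+4n.\]
Choose distinct strings $s(\mu,\nu)\in\{0,1\}^{3n}$ for $(\mu,\nu)\in\Lambda^2$, and let $v_{\mu\nu}:=g_0^{2r}g_1g_{s(\mu,\nu)}$. For $c\in\mathcal F$ we have $u_\mu^*cu_{\mu'}\in C_r$. So lemma \ref{marker} and \eqref{append} give
\begin{equation}\label{orth}
Pv_{\mu\nu}^*u_\mu^*cu_{\mu'}v_{\mu'\nu'}P=\delta_{\mu,\mu'}\delta_{\nu,\nu'}\,\tau(u_\mu^*cu_\mu)P.
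\end{equation}

Let $X:=PaE+\frac12PaP$. Since $EaE=0$, we have $X+X^*=a$. Also $X=PX$ and $EX^*XE=Ea^2E=E$. Define
\[T:=\sum_{\mu,\nu\in\Lambda}u_\mu v_{\mu\nu}Xv_{\nu\mu}^*u_\nu^*.\]
Then $T+T^*=\sum_{\mu,\nu}u_\mu v_{\mu\nu}av_{\nu\mu}^*u_\nu^*$ lies in $M_N(C)$. The range condition holds because $X=PX$ and $2n-q>\ell$. By \eqref{orth},
\begin{equation}\label{cov}
T^*cT=\sum_\mu\tau(u_\mu^*cu_\mu)\sum_\nu u_\nu Y_{\nu\mu}u_\nu^*,\qquad Y_{\nu\mu}:=v_{\nu\mu}X^*Xv_{\nu\mu}^*.
\end{equation}

Now let $n\to\infty$. We have $E(Y_{\nu\mu}-1)E=0$, and $\|Y_{\nu\mu}\|=O(n^2)$ by \eqref{growth}. The row $G:=2^{-n/2}(g_s)_{s\in\{0,1\}^n}$ is bounded in $n$, and $\|G(P\otimes1)\|=2^{-n/2}$. As in lemma \ref{limit}, it follows that
\[\Big\|\sum_\nu u_\nu(Y_{\nu\mu}-1)u_\nu^*\Big\|\leq\sum_k\|y_k\|^2\,\big\|G\operatorname{diag}_s(Y_{(k,s)\mu}-1)\,G^*\big\|=O(n^22^{-n/2}),\]
uniformly in $\mu$. Finally, $e_n:=\sum_\nu u_\nu u_\nu^*=\sum_ky_k\Psi^n(1)y_k^*$ converges to $e$. By traciality,
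\[\sum_\mu\tau(u_\mu^*cu_\mu)=\tau(e_nc),\qquad\sum_\mu|\tau(u_\mu^*cu_\mu)|\leq\|c\|\tau(e_n).\]
So \eqref{cov} converges to $\tau(ec)e$.
\end{proof}

We now allow exceptional families again.

\begin{thm}\label{main2}
The following are equivalent: \textup{(i)} $C$ is simple; \textup{(ii)} $(C,\omega)$ is selfless; \textup{(iii)} $(C,\omega)$ is completely selfless; \textup{(iv)} $\sum_j(1-\alpha_j)>1$ and, if $J$ is finite, $\sum_j(1-\beta_j)\geq1$. In this case $C$ is purely infinite if some $\varphi_j$ is nontracial. Otherwise it has stable rank one, strict comparison, and a unique tracial state.
\end{thm}

\begin{proof}
Clearly (iii) implies (ii), and (ii) implies (i) by (R1). If (iv) fails, then lemma \ref{exist} or proposition \ref{compacts} gives a finite-dimensional representation of $C$ or a nonzero compact operator in $C$. Since $H$ and $C$ are infinite-dimensional, $C$ is not simple.

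Assume (iv). The family is not exceptional. Indeed, two copies of $\CC^2$ both have $\alpha_j\geq\frac12$, while a pure state on $M_2$ has $\beta=1$ and every finite-dimensional factor has $\beta>0$. By theorem \ref{structure2}, $I=C$ and $C\cap\K=0$, so $C$ is simple.

If some $\varphi_j$ is nontracial, then $C$ is purely infinite by theorem \ref{structure2}, and (iii) holds by (R2). Otherwise, apply proposition \ref{toeplitz} with $N=1$ and $e=1$, for each triple $(\mathcal F,\epsilon,\ell)$ with $1\in\mathcal F$ and $\epsilon\leq1$. Along a cofinal ultrafilter on these triples, we obtain an isometry as in (R3). This proves (iii), and (R1) gives the last statement.
\end{proof}

\begin{thm}\label{sr2}
If every $\varphi_j$ is tracial, then $C$ has stable rank one.
\end{thm}

\begin{proof}
Each element of $C$ lies in the $C^*$-algebra generated by nontrivial separable unital subalgebras of countably many factors. As $\tau$ is faithful, this is their reduced free product. So we may assume $C$ is separable. The exceptional case $\CC^2*\CC^2$ is covered by \cite{DYK}, so we exclude it.

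Since $\tau$ is faithful and finite, $C\cap\K$ is a direct sum of matrix algebras, each a direct summand of $C$. The corresponding irreducible representations of $C$ vanish on $I$, by the minimality of $I$. Hence $I\cap\K=0$, and $I$ is simple and infinite-dimensional.

Put $d(x):=\lim_n\tau(x^{1/n})$. We claim that $x\precsim y$ whenever $x,y\in M_N(I)_+$ are contractions with $d(x)<d(y)$. Let $\epsilon>0$ and $x_0:=(x-\epsilon)_+$. Choose positive contractions $f\in C^*(x)$ and $g\in C^*(y)$, vanishing at $0$ as functions, with $fx_0=x_0$ and $\tau(g^2)>d(x)\geq\tau(f^2)$. Fix $\theta\in(0,1)$ with
\[\kappa:=(1-\theta)\big(\tau(g^2)-\theta^{-1}\tau(f^2)\big)>0.\]
Let $\delta>0$. Apply proposition \ref{toeplitz} with $\mathcal F=\{f^2,g^2\}$ and with $e$ far out in an approximate unit of $M_N(I)$. This gives $T$ with
\[\|fT\|^2\leq\tau(f^2)+\delta,\qquad\|x_0^{1/2}T^*g^2Tx_0^{1/2}-\tau(g^2)x_0\|\leq\delta.\]
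Put $Y:=gTx_0^{1/2}$ and $Z:=gT^*x_0^{1/2}=gT^*fx_0^{1/2}$. Then $Z^*Z\leq\|fT\|^2x_0$, so
\[(Y+Z)^*(Y+Z)\geq(1-\theta)(Y^*Y-\theta^{-1}Z^*Z)\geq\kappa x_0-(1+\theta^{-1})\delta1.\]
Now $Y+Z=g(T+T^*)x_0^{1/2}$ lies in $M_N(C)$, so the left side is Cuntz below $y$. Letting $\delta\to0$ gives $x_0\precsim y$, and letting $\epsilon\to0$ proves the claim.

By cutting down, the claim extends to the Cuntz semigroup of $I$, on which $d$ is faithful and additive. If $(k+1)[x]\leq k[y]$, then each nonzero $(x-\epsilon)_+$ has $d((x-\epsilon)_+)<d(y)$, so $[x]\leq[y]$. This is almost unperforation.

As $I$ contains infinitely many nonzero orthogonal positive elements, $d$ takes arbitrarily small positive values. Hence its range is dense in $[0,\infty]$. If $0<d(x)<\infty$, choose $y$ with $d(x)/(k+1)<d(y)<d(x)/k$. Then $k[y]\leq[x]\leq(k+1)[y]$. If $d(x)$ is $0$ or $\infty$, then $y=x$ works. This is almost divisibility, so $I$ has stable rank one by (R4).

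Finally, let $x\in C$. After a small perturbation, its image in the finite-dimensional algebra $C/I$ is invertible. That image is an exponential, so it lifts to an invertible $w\in C$. Then $w^{-1}x\in1+I$ is a limit of invertible elements, and hence so is $x$.
\end{proof}

\section{Permanence Properties}

By \cite[Proposition 3.1]{GOU}, a free product with a selfless factor is selfless. Theorem \ref{main} identifies exactly which factors have this effect.

\begin{cor}\label{absorb}
Let $A\neq\CC$ and let $\varphi$ induce a faithful GNS representation. Then $(A,\varphi)*(B,\psi)$ is selfless for every nontrivial $(B,\psi)$ with faithful GNS representation if and only if $\alpha(A,\varphi)=\beta(A,\varphi)=0$. This holds, for every state $\varphi$, when $A$ is simple and infinite-dimensional.
\end{cor}

\begin{proof}
If both numbers vanish, condition (iv) of theorem \ref{main} holds, since $\alpha(B,\psi)<1$. If $\alpha(A,\varphi)>0$, it fails for $B=\CC^2$ with an atom of weight at least $1-\alpha(A,\varphi)$. If $\beta(A,\varphi)>0$, it fails for $B=M_2$ with a pure state. A simple, unital, infinite-dimensional algebra has no finite-dimensional representations and meets the compact operators trivially.
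\end{proof}

The hypothesis of \cite[Corollary E]{KP} is also a special case. Let $u$ be a Haar unitary in the centralizer of $\varphi$. Then $\sigma(u)$ commutes with $D_\sigma$. If $D_\sigma\neq0$, then $\sigma(u)$ has an eigenvector in a nonzero eigenspace of $D_\sigma$, and the distribution of $u$ has an atom. So every $D_\sigma$ vanishes.

For infinitely many factors the statement simplifies.

\begin{cor}\label{infinite}
Let $J$ be infinite and some $\varphi_j$ nontracial. Then $C$ has an essential, purely infinite, simple ideal of finite codimension. It equals $C$ if and only if $\sum_j(1-\alpha_j)>1$.
\end{cor}

\begin{proof}
In theorem \ref{structure} we have $C\cap\K=0$, so $I$ is the smallest nonzero ideal.
\end{proof}

The sufficient condition of \cite[Theorem 6]{GOU} is $\sum_j\delta_j>1$. Here $\delta_j$ is the norm of $\varphi_j$ on the ideal generated by the positive elements of $\ker\varphi_j$. A representation $\sigma$ with $D_\sigma$ invertible vanishes on that ideal, so $\delta_j\leq1-\alpha_j$. The gap can be large. Give $M_2\oplus M_2$ weight $1-\epsilon_j$ on the trace of the first summand, and weight $\epsilon_j$ on a pure state of the second. Then $\delta_j=\epsilon_j$, while $1-\alpha_j>\frac34$.

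\section{Isomorphisms of Reduced Free Products}

In \cite[Corollary 4.2]{GOU}, Kirchberg algebras are obtained from two factors, one of which is selfless. We can replace that assumption by the exact one.

\begin{cor}
Let $A,B\neq\CC$ be separable, nuclear, and satisfy the UCT. Let $\varphi,\psi$ induce faithful GNS representations, with $\psi$ pure. Then $(A,\varphi)*(B,\psi)$ is a Kirchberg algebra satisfying the UCT if and only if $A\cap\K(H_\varphi)=0$ or $B\cap\K(H_\psi)=0$.
\end{cor}

\begin{proof}
The free product is nuclear and satisfies the UCT, as explained in the proof of \cite[Theorem 4.1]{GOU}. The state $\psi$ is nontracial and $\alpha(B,\psi)=0$. Also $\beta(B,\psi)$ is $1$ if $B\cap\K(H_\psi)\neq0$, and $0$ otherwise. Finally, $\beta(A,\varphi)=0$ exactly when $A\cap\K(H_\varphi)=0$. Now apply theorem \ref{main}.
\end{proof}

By the Kirchberg--Phillips theorem, these free products are determined by their unital $K$-theory, which is computed as in \cite[Section 4]{GOU}. For example, let $\lambda$ be Lebesgue measure and $\psi$ a pure state on $M_n$, with $n\geq2$. Then $(C([0,1]),\lambda)*(M_n,\psi)$ has $(K_0,[1],K_1)\cong(\mathbb Z,n,0)$, so it is isomorphic to $M_n(\mathcal O_\infty)$, although neither factor is selfless.

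\end{document}
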